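\documentclass[a4paper,10pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\SL{\mathrm{SL}_2(\R)}
\def\P{\mathcal{P}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{ThmA}{Theorem 1 a)}
\newtheorem*{ThmB}{Theorem 1 b)}
\newtheorem*{ThmTwo}{Theorem 2}
\newtheorem*{ThmThree}{Theorem 3}
\newtheorem*{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\title{The Veech alternative and invariant measures\\ on infinite translation coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the locally finite invariant measures of the straight line flow on
$\Z$-coverings with lattice Veech group, and on $\Z^d$-coverings with a lattice of
affine maps commuting with the deck group. Outside a set of directions of Hausdorff
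dimension less than $1$, the ergodic measures form one family, parametrised by $\R^d$.
For unramified coverings this holds in every non-periodic direction, which is the full
Veech alternative. For Finster's infinite coverings of the double-$n$-gon it fails in an
uncountable dense set of non-periodic directions.
\end{abstract}

\section{Introduction}

On a finite translation surface with lattice Veech group, the \textit{Veech alternative}
determines the invariant measures of the straight line flow in every direction: either
the direction is periodic, or the area is the only invariant measure (see \cite{Vee89}).
There are also infinite translation surfaces with lattice Veech group. The infinite
staircase and the surfaces $Y_{n,\infty}$ of \cite{Fin11} are examples, and both are
$\Z$-coverings of finite surfaces. We study what becomes of the alternative on such
coverings.

Let $Y\to X$ be a covering of a finite translation surface with deck group $G=\Z^d$.
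A locally finite invariant measure $m$ is a \textit{Maharam measure} with parameter
$\eta\in\mathrm{Hom}(G,\R)\cong\R^d$ if
$$m(\tau A)=e^{\eta(\tau)}\,m(A)\qquad\text{for all }\tau\in G\text{ and all Borel sets }A.$$
Such measures are usually present for every $\eta$, so unique ergodicity has to be
replaced by the following notion. We call $\theta$ a \textit{Maharam direction} if $X$
has no saddle connection in direction $\theta$, every ergodic locally finite invariant
measure of the flow on $Y$ is a Maharam measure, and there is exactly one of them, up to
scaling, for each $\eta$. In such a direction the area is ergodic, and it is the only
invariant measure whose mass grows subexponentially along $G$.

Our first result is a criterion for arbitrary base surfaces. We describe the covering by
its monodromy $\kappa$ and put $g_t=\mathrm{diag}(e^t,e^{-t})$.

\begin{ThmA}
Suppose that for some $t_k\to\infty$ the pairs $(g_{t_k}X,\kappa)$ converge to a pair
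$(X_*,\kappa_*)$, and that $X_*$ has no vertical saddle connection. Then the vertical
direction of $Y$ is a Maharam direction.
\end{ThmA}

We call $Y\to X$ a \textit{lattice covering} if the derivatives of the affine maps of
$Y$ which commute with $G$ form a lattice. For $d=1$ this only says that the Veech group
of $Y$ is a lattice.

\begin{ThmB}
On a lattice covering, the directions which are not Maharam directions form a meagre set
of Hausdorff dimension less than $1$.
\end{ThmB}

In a periodic direction of $X$, each cylinder lifts to closed cylinders or to infinite
\textit{strips}. Only the cusps with strips can produce exceptional directions.

\begin{ThmTwo}
Let $Y\to X$ be a lattice covering and $\theta$ a non-periodic direction. If the geodesic
ray of $\theta$ avoids some neighbourhood of each cusp with strips, then $\theta$ is a
Maharam direction.
\end{ThmTwo}

\begin{Cor}
On an unramified lattice covering, every direction either decomposes $Y$ into closed
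cylinders or is a Maharam direction.
\end{Cor}

So the Veech alternative holds without exceptions for unramified lattice coverings.
Examples are the $\Z$-coverings of the Eierlegende Wollmilchsau given by absolute classes
of zero holonomy, since its affine group acts on these classes through a finite group
(see \cite{MY10}). In the ramified case the alternative can fail.

\begin{ThmThree}
For odd $n\geq5$ there is an uncountable dense set of non-periodic directions in which the
flow on $Y_{n,\infty}$ has an ergodic locally finite measure that is not a Maharam
measure. In these directions there is also a non-ergodic Maharam measure for every
parameter $\eta\neq0$.
\end{ThmThree}

The classification by Maharam measures was known in special cases. Hooper, Hubert and
Weiss \cite{HHW13} deduced it for all irrational directions of the infinite staircase from
the work of Aaronson, Nakada, Sarig and Solomyak \cite{ANSS02}. Conze \cite{Con09} studied
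the question for step functions over circle rotations. Hooper \cite{Hoo15} classified the
invariant measures on surfaces built from two multitwists, for a class of directions in
the limit set of the group which these generate. For general base surfaces, Tumarkin
\cite{Tum} treated the self-similar directions (see also \cite{ACRT26}). There are
countably many of these on a given surface, and they are covered by Theorem~1~a).

For the area alone, Hubert and Weiss \cite{HuW13} proved ergodicity in almost every
direction on lattice $\Z$-coverings with a strip. Some hypothesis on the covering is
needed, since Fr\k{a}czek and Ulcigrai \cite{FU14} found recurrent $\Z$-coverings of
lattice surfaces on which the area is almost never ergodic.

As in \cite{ANSS02} and \cite{Sar04}, we study the group of deck transformations which
preserve the class of a given ergodic measure. As in \cite{HuW13}, we test it against
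finite intermediate coverings. Our tool is an inequality between a measure and finitely
many of its translates, which holds for all invariant measures at once. We do not
determine the exceptional directions of a ramified covering exactly.

\section{Basic definitions and preliminaries.}
\label{sec:basic}

Let $X$ be a finite translation surface with a finite non-empty set $\Sigma$ of singular
points, which may include marked points. A surjective homomorphism
$\kappa:H_1(X\setminus\Sigma;\Z)\to G=\Z^d$, $d\geq1$, defines a connected covering
$Y\to X\setminus\Sigma$. Thus $Y$ contains no singular points. The covering is
\textit{unramified} if $\kappa$ vanishes on the loops around the points of $\Sigma$.
We write $|A|$ for the area of $A$, and $F\subset Y$ for a polygonal fundamental domain of
$G$. Pairs $(X_k,\kappa_k)$ \textit{converge} to $(X_*,\kappa_*)$ if, with suitable
markings, $X_k\to X_*$ in the stratum and $\kappa_k=\kappa_*$ for large $k$.

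\begin{lemma}
If $d=1$ and the Veech group of $Y$ is a lattice, then $Y\to X$ is a lattice covering.
\end{lemma}
\begin{proof}
The translation group of $Y$ acts freely on the eastward horizontal separatrices, and $G$
has finitely many orbits on them. So $G$ has finite index in the translation group. The
latter is finitely generated and therefore has only finitely many subgroups of this
index. It is normal in the affine group, so a subgroup of finite index of the affine group
normalises $G$. A further subgroup of index at most $2$ commutes with $G=\Z$.
\end{proof}

For a lattice covering we fix a torsion free subgroup $\Gamma$ of finite index in the
affine group of $X$, whose elements have lifts commuting with $G$. We identify $\Gamma$
with its group of derivatives. The pair $(hX,\kappa)$ then depends only on
$h\Gamma\in\SL/\Gamma$. If the rotation $r_\theta$ makes $\theta$ vertical, the
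\textit{geodesic ray} of $\theta$ is $t\mapsto g_tr_\theta\Gamma$, $t\geq0$. By
\cite{Vee89}, the directions of saddle connections are exactly the periodic directions,
these are the parabolic fixed points of $\Gamma$, and all other directions are uniquely
ergodic on $X$. A cusp \textit{has strips} if $\kappa$ is non-zero on the core curve of
some cylinder in the corresponding directions.\\

Now assume that $X$ has no vertical saddle connection. Choose a horizontal segment $I$
which starts at a singular point and ends on a vertical separatrix, as in the
\textit{zippered rectangle} construction of \cite{Vee82}. The first return map
$f:I\to I$ is a minimal interval exchange without connections. The return map on $Y$ is
the skew product
$$(x,\tau)\mapsto(f(x),\tau+\varphi(x)),$$
where $\varphi$ is the value of $\kappa$ on the return loop.

Doubling the points of $I$ on separatrices gives a Cantor set $\widehat I$, on which $f$
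is a minimal homeomorphism and $\varphi$ is continuous. We let $\widehat Y$ be the
suspension of the skew product on $\widehat I\times G$. It arises from $Y$ by replacing
each separatrix by a left and a right copy, which continue through the singular point.
We call the countably many leaves obtained in this way \textit{singular}.

An \textit{invariant measure} is a non-zero flow invariant measure on $\widehat Y$ that is
finite on each translate of $F$. We use the same letter for its image on $Y$. The
invariant measures without mass on singular leaves are precisely the flow invariant Radon
measures on $Y$ without mass on separatrices. Indeed, each zippered rectangle has a
horizontal cross section that is relatively compact in $Y$. Every invariant measure is an
integral of ergodic ones, and two ergodic ones are proportional or mutually singular.
Convergence of measures always means vague convergence on $Y$.

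\section{Comparing a measure with its translates.}
\label{sec:compare}

A \textit{cell structure} is a $G$-invariant partition $\P$ of $\widehat Y$ with finitely
many orbits of cells. Each cell is required to have positive area and to lie in finitely
many translates of $F$. For an invariant measure $m$, let $m^{\P}$ be the measure with
constant density $m(P)/|P|$ on each cell $P$. A sequence $(\P_k)$ is \textit{fine} if
$m^{\P_k}\to m$ for every invariant measure $m$.

\begin{lemma}
\label{lem:main}
Assume that the vertical flow on $X$ is uniquely ergodic and has no saddle connection,
and that the following two conditions hold.
\begin{itemize}
\item[(A)] For every proper subgroup $G'<G$ of finite index there are a fine sequence
$(\P_k)$, a finite set $S\subset G\setminus G'$ and $C>0$ such that
$$m(P)\leq C\sum_{\tau\in S}m(\tau P)$$
for all $k$, all $P\in\P_k$ and all invariant measures $m$.
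\item[(B)] There are a fine sequence $(\P_k)$, a finite set $S\subset G$ and $C>0$ such
that each $\P_k$ has orbit representatives $P_1,\dots,P_r$ with
$$m(P_i)\leq C\sum_{\tau\in S}m(\tau P_j)$$
for all $i,j$ and all invariant measures $m$.
\end{itemize}
Then the vertical direction is a Maharam direction, and no invariant measure has mass on a
single leaf.
\end{lemma}

The proof is divided into three steps.

\subsubsection*{Step 1: Every ergodic measure is a Maharam measure}

Let $m$ be ergodic. Put $(\tau^*m)(A)=m(\tau A)$, and let $H$ be the subgroup of those
$\tau\in G$ for which $\tau^*m$ is proportional to $m$.

For $\tau\notin H$ the measures $m$ and $\tau^*m$ are mutually singular on $Y$. This is
clear if $m$ has no mass on any leaf, because $\widehat Y\to Y$ is then injective almost
everywhere. Otherwise $m$ is carried by one leaf. As $X$ has neither closed vertical leaves
nor vertical saddle connections, this leaf projects injectively to $X$. So it is disjoint
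in $Y$ from all its non-trivial translates, and $H=0$.

Suppose $H\neq G$, and choose a proper subgroup $G'\supset H$ of finite index. Condition
(A) gives $m^{\P_k}\leq C\sum_{\tau\in S}\tau^*m^{\P_k}$. In the limit,
$$m\leq C\sum_{\tau\in S}\tau^*m .$$
The right hand side is singular to $m$, since $S\cap H=\emptyset$. This contradiction
shows $H=G$. Hence $m$ is a Maharam measure, and it is not carried by a leaf.

\subsubsection*{Step 2: Uniqueness}

Let $m$ and $m'$ be ergodic with the same parameter $\eta$. By (B) there is a constant
$C_\eta$ with $m(P_i)\leq C_\eta\, m(P_j)$, and likewise for $m'$. In particular all cells
have positive mass. The ratio $m(P)/m'(P)$ is constant on $G$-orbits. If $r_k$ is its
maximum on $\P_k$, we obtain
$$m^{\P_k}\leq r_k\,(m')^{\P_k}\leq C_\eta^2\,m^{\P_k}.$$
The second inequality shows that $r_k$ is bounded. The first then gives $m\leq r\,m'$ for
some $r$, so $m$ and $m'$ are proportional.

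\subsubsection*{Step 3: Existence}

The Birkhoff averages $\varphi_j/j$ of $\varphi$ converge uniformly on $\widehat I$ to a
constant. If this constant were non-zero, every leaf would leave each translate of $F$ for
good in both time directions. The length measure on a leaf would then be an ergodic
invariant measure, contrary to Step~1. So $\varphi_j/j\to0$ uniformly.

Fix $\eta$. By the Schauder--Tychonoff theorem there are a probability measure $\nu$ on
$\widehat I$ and $\lambda>0$ with $f_*(e^{-\eta\circ\varphi}\nu)=\lambda\nu$. Then
$\lambda^j=\int e^{-\eta\circ\varphi_j}\,d\nu=e^{o(j)}$, so $\lambda=1$. It follows that
$A\times\{\tau\}\mapsto e^{\eta(\tau)}\nu(A)$ is invariant under the skew product. Its
suspension is a Maharam measure $m$ with parameter $\eta$.

By Step~1, the ergodic components of $m$ are Maharam measures with parameters
$\eta_\omega$. Normalising all measures on $F$, we get a probability measure $d\omega$ with
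$$e^{\eta(\tau)}=\int e^{\eta_\omega(\tau)}\,d\omega\qquad\text{for all }\tau\in G.$$
Applied to $\tau$ and $2\tau$, this shows that $e^{\eta_\omega(\tau)}$ has variance zero.
So $\eta_\omega=\eta$ almost surely, and $m$ is ergodic by Step~2. \qed

\section{The Maharam directions.}

\subsection{Returning coverings.}

The goal of this section is the proof of Theorem~1. We prove a slightly stronger form of
part a), in which it suffices to return to a fixed neighbourhood.

\begin{proposition}
\label{prop:return}
Let $(X_*,\kappa_*)$ be a pair without vertical saddle connections. Then $X_*$ has a
neighbourhood $\mathcal U$ with the following property. If for some $t_k\to\infty$ the pair
$(g_{t_k}X,\kappa)$ is isomorphic to $(X_k,\kappa_*)$ with $X_k\in\mathcal U$, then the
vertical direction of $Y$ is a Maharam direction.
\end{proposition}

\begin{proof}
Take zippered rectangles for $X_*$. Let $I_\alpha$ be the exchanged intervals and
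$\varphi(\alpha)\in G$ the value of $\kappa_*$ on the return loop of $I_\alpha$. We claim
that for some $L$ every itinerary $\alpha_0\alpha_1\dots\alpha_L$ of the interval exchange
has these two properties:
\begin{enumerate}
\item It contains every letter.
\item The sums $\varphi(\alpha_0)+\dots+\varphi(\alpha_{j-1})$, taken over all $j$ with
$\alpha_j=\alpha_0$, generate $G$.
\end{enumerate}
The first follows from minimality. For the second, consider the first return loops to
$I_{\alpha_0}$. Together with $I_{\alpha_0}$ they form a graph. Each complementary region
retracts to a connected union of vertical sides of rectangles. This union is a tree with at
most one singular point, because there are no vertical saddle connections. So the regions
are discs with at most one puncture, and the loops generate $H_1(X_*\setminus\Sigma;\Z)$.
By minimality every sufficiently long orbit runs through all these loops. Their values
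under $\kappa_*$ are differences of consecutive sums in 2., which proves the claim.

The interval exchange has no connections. Hence there is a relatively compact
neighbourhood $\mathcal U$ of $X_*$ on which the zippered rectangles persist, with the
same itineraries $\alpha_0\dots\alpha_L$, and with widths and heights bounded above and
below. Let $S$ be the finite set of all partial sums of $\varphi$ along these itineraries,
including $0$.

Now let $X$ be as in the statement. It has no vertical saddle connection, because such a
connection would become short on $g_{t_k}X$. Its vertical flow is uniquely ergodic by
Masur's criterion, which says that this holds whenever $g_tX$ returns to a compact set at
arbitrarily large times (see \cite{Mas92}).

Let $\P_k$ consist of the lifts $R(\alpha,\sigma)$, $\sigma\in G$, of the rectangles of
$g_{t_k}X$. On each rectangle, an invariant measure $m$ is the product of a transverse
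measure with vertical length. So $m^{\P_k}$ arises from $m$ by moving mass horizontally
inside the rectangles. In the metric of $Y$ these have width $O(e^{-t_k})$. Hence $(\P_k)$
is fine.

Let $w(\alpha,\sigma)$ be the transverse measure of the base of $R(\alpha,\sigma)$, and
let $G'<G$ be a proper subgroup. By 2., each point of this base reaches the base of
$R(\alpha,\sigma+\tau)$, for some $\tau\in S\setminus G'$, after at most $L$ steps of the
skew product. Every iterate of the skew product is injective and preserves the transverse
measure. Therefore
$$w(\alpha,\sigma)\leq L\sum_{\tau\in S\setminus G'}w(\alpha,\sigma+\tau).$$
In the same way, 1.\ gives
$$w(\alpha,0)\leq (L+1)\sum_{\tau\in S}w(\beta,\tau)\qquad\text{for all letters }\alpha,\beta .$$
The heights of the rectangles of $\P_k$ are comparable, uniformly in $k$. So these
inequalities are (A) and (B), and Lemma~\ref{lem:main} applies.
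\end{proof}

Theorem~1~a) is an immediate consequence.

\begin{proof}[Proof of Theorem 1 b)]
Choose $h\in\SL$ such that $hX$ has no vertical saddle connection.
Proposition~\ref{prop:return} gives a non-empty open set $\mathcal V\subset\SL/\Gamma$
such that every direction whose ray meets $\mathcal V$ at arbitrarily large times is a
Maharam direction. These directions form a $G_\delta$ set. Its complement is the union of
the sets $E_j$, $j\in\mathbb N$, of directions whose rays miss $\mathcal V$ after time $j$.

Let $\mathcal V'$ be a non-empty open set with compact closure in $\mathcal V$. By
\cite{EKP15}, the points of $\SL/\Gamma$ whose forward orbit misses $\mathcal V'$ form a
set of Hausdorff dimension $3-c$, with $c>0$. This set contains $b\,g_jr_\theta\Gamma$ for
all $\theta\in E_j$ and all lower triangular $b$ close to the identity. Hence
$\dim E_j\leq1-c$ for every $j$. In particular the $G_\delta$ set is dense.
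\end{proof}

\begin{remark}
Proposition~\ref{prop:return} also applies without the lattice property. Suppose that the
affine maps commuting with $G$ give a Fuchsian group of the first kind. The directions whose
rays return to a small neighbourhood of a point on a closed geodesic then form a dense
$G_\delta$ set of Maharam directions. By \cite{Par18} this covers the periodic wind-tree
models over lattice surfaces.
\end{remark}

\subsection{Cusps without strips.}

We now prove Theorem~2. After a rotation, $\theta$ is vertical. The ray $g_t\Gamma$ has
limit points, because $\theta$ is not periodic. By Theorem~1~a) we may assume that the
vertical direction of \textit{every} limit point is periodic. The ray of a limit point then
runs into a cusp, and our ray enters this cusp arbitrarily deeply. By assumption the cusp
has no strips.

We verify (A) and (B) in four steps, using cylinders as cells. Fix a subgroup $G'\leq G$ of
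finite index, and let $Z$ be the finite translation surface obtained from $Y/G'$. The
elements of $\Gamma$ lift to $Z$, and $\Gamma$ has finitely many cusps. So the area of a
union of parallel cylinders of $Z$ takes only finitely many values. Let $N$ be the number
of these values.

\subsubsection*{Step 1: A chain of periodic directions}

For $j=0,\dots,N$ we construct times $t^j_k\to\infty$, periodic directions $\xi^j_k$
without strips, and factorisations $g_{t^j_k}=h^j_k\gamma^j_k$ with $\gamma^j_k\in\Gamma$
and $h^j_k\to h^j$, such that:
\begin{itemize}
\item $\xi^j=\gamma^j_k\xi^j_k$ is independent of $k$ and is vertical on $h^jX$;
\item for $j\geq1$, $\zeta^j=\gamma^j_k\xi^{j-1}_k$ is independent of $k$ and is horizontal
on $h^jX$.
\end{itemize}
For $j=0$ choose any convergent sequence on the ray. Whenever $h^j$ has been found, the
first condition defines $\xi^j$ and $\xi^j_k$.

To pass from $j$ to $j+1$, fix a $\Gamma$-invariant family of disjoint horoballs at the
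cusps. The ray stays in the horoball of $\xi^j_k$ for a time which tends to infinity with
$k$. It leaves again, since $\theta$ is not periodic. Let $t^{j+1}_k$ be the exit time. The
exit points lie in a compact set modulo $\Gamma$, so along a subsequence there is a
factorisation with $h^{j+1}_k\to h^{j+1}$. Only finitely many horoballs meet a compact subset
of the hyperbolic plane. So we may assume that $\zeta^{j+1}=\gamma^{j+1}_k\xi^j_k$ is
constant. The limit geodesic stays in the horoball of $\zeta^{j+1}$ at all negative times,
which means that $\zeta^{j+1}$ is horizontal on $h^{j+1}X$.

In direction $\xi^j_k$ the surface $Y$ decomposes into closed cylinders. We call them the
cylinders of \textit{stage} $j$, and let $\P_k$ be the decomposition of stage $0$. Every
vertical leaf meets such a cylinder in segments which cross it from one boundary to the
other. The restriction of an invariant measure to the cylinder is therefore an integral of
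length measures on such crossings.

The sequence $(\P_k)$ is fine. Indeed, let $(v_1,v_2)$ be the holonomy of a cylinder
$P\in\P_k$. Then $|v_2|$ is comparable to $e^{t^0_k}$, and $v_1=o(e^{-t^0_k})$. So the width
of $P$ tends to $0$. A crossing has length $|P|/|v_1|$, so the number of its turns around
$P$ tends to infinity. Project orthogonally to the core curve of $P$. This moves points by
at most the width, and the images of $m$ and $m^{\P_k}$ agree up to a factor which tends to
$1$ uniformly. Hence $m^{\P_k}\to m$.

\subsubsection*{Step 2: Densities in consecutive stages}

Let $m$ be an invariant measure and put $D(P)=m(P)/|P|$. We say that a cylinder $P$ of stage
$j-1$ and a cylinder $P'$ of stage $j$ are \textit{adjacent} if their interiors meet.

A lift of $\gamma^j_k$ carries $P$ and $P'$ to a horizontal and a vertical cylinder of
$h^jY$. Their intersection is a union of rectangles spanning $P'$. The flow is carried to a
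direction which tends to the vertical as $k\to\infty$. So a crossing of $P'$ spends the
proportion $(1+o(1))\,|P\cap P'|/|P'|$ of its time in $P$. This is uniform, as there are only
finitely many $G$-orbits of adjacent pairs. For large $k$, independently of $m$, we get
$$\tfrac12\,|P\cap P'|\,D(P')\;\leq\; m(P\cap P')\;\leq\;2\,|P\cap P'|\,D(P').$$
Thus there is $c>0$, independent of $k$ and $m$, with
\begin{equation}
\label{eq:density}
c\,\max_{P'}D(P')\;\leq\;D(P)\;\leq\;2\,\max_{P'}D(P'),
\end{equation}
where $P'$ runs through the cylinders of the next stage which are adjacent to $P$.

\subsubsection*{Step 3: The adjacency graph}

The cylinders of stages $0,\dots,N$ and their adjacencies form a locally finite graph. The
group $G$ acts on it freely, with finitely many orbits. We claim that, after passing to a
subsequence, this $G$-graph is independent of $k$.

The part between stages $j-1$ and $j$ is isomorphic to the fixed graph of the directions
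$\zeta^j$ and $\xi^j$. Two consecutive parts are glued by a lift of an element of $\Gamma$
which carries $\xi^j$ to $\zeta^{j+1}$. These elements form one coset of the stabiliser of
$\xi^j$, in which the multitwists have finite index. As there are no strips, a multitwist
has a lift which maps every cylinder of $Y$ to itself. So there are only finitely many
gluings up to $G$, and changing a gluing by an element of $G$ gives an isomorphic $G$-graph.
This proves the claim.

A \textit{descendant} of a cylinder of stage $0$ is a cylinder reached from it by a path
which passes from each stage to the next. On $Z$, let $V_j$ be the union of the descendants
of stage $j$ of a given cylinder. Then $V_j\subset V_{j+1}$ up to null sets. If both have the
same area, then $V_j$ is almost invariant under the flows in two transverse directions, and
so it is all of $Z$. By the choice of $N$ we have $V_N=Z$. Lifting paths to $Y$, we obtain:
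\begin{quote}
If $Q$ has stage $0$ and $P''$ has stage $N$, then $P''$ is a descendant of $\tau Q$ for
some $\tau\in G'$.
\end{quote}

\subsubsection*{Step 4: The conditions (A) and (B)}

Let $P$ and $Q$ be cylinders of stage $0$ in the fixed graph. The cylinder $P$ has finitely
many descendants $P''$ of stage $N$. By Step~3 there is a finite set $S'\subset G'$ such that
each of them is a descendant of some $\tau Q$ with $\tau\in S'$. Applying
\eqref{eq:density} $N$ times in each direction, we get
$$D(P)\;\leq\;2^N\max_{P''}D(P'')\;\leq\;(2/c)^N\max_{\tau\in S'}D(\tau Q).$$
If $G'\neq G$, choose $\tau_0\notin G'$ and take $Q=\tau_0P$, for $P$ in a set of orbit
representatives. This gives (A). If $G'=G$, let $P$ and $Q$ both run through the orbit
representatives. This gives (B), since the areas of the cylinders take finitely many values.
Lemma~\ref{lem:main} completes the proof of Theorem~2. \qed

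\begin{proof}[Proof of the Corollary]
We have to show that an unramified lattice covering has no strips. In a periodic direction,
$\Gamma$ contains a multitwist with multiplicities $k_i>0$ along the core curves $c_i$. It
fixes each coordinate $v\in H^1(X;\Z)$ of $\kappa$. Hence
$\sum_i k_i\,\langle c,c_i\rangle\,v(c_i)=0$ for all $c\in H_1(X;\Z)$. If $c$ is the
Poincar\'e dual of $v$, this reads $\sum_ik_i\,v(c_i)^2=0$. So $\kappa(c_i)=0$ for all $i$.
\end{proof}

\section{The infinite coverings of the double-n-gon.}

Let $n\geq5$ be odd. We recall the surface $Y=Y_{n,\infty}$ from \cite{Fin11}. Take copies of
the double-$n$-gon $X_n$, indexed by $\Z$, with edges $x_0,\dots,x_{n-1}$ and with $x_0$
horizontal. The edges $x_{(n-1)/2}$ join copy $2j$ to copy $2j+1$, and the edges
$x_{(n+1)/2}$ join copy $2j$ to copy $2j-1$. All other edges are glued within their own
copy. The translation $\tau$ which adds $2$ to the index makes $Y$ a $\Z$-covering of a finite
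surface, and the Veech group of $Y$ is a lattice. We use the following facts from
\cite[Sections 4.2 and 5]{Fin11}.

\begin{enumerate}
\item Horizontally, $Y$ consists of two strips and of closed cylinders. Let $\mathcal S$ be
the union of the strips, and $W_i\neq\emptyset$ the union of the closed cylinders in copy $i$.
Each strip has the even copies on one side and the odd copies on the other.
\item There is an affine map $T$, commuting with $\tau$, whose derivative is a horizontal
shear. For even $i$ it twists each cylinder of $W_i$ once. For odd $i$ it acts on $W_i$ as this
twist followed by $\tau$. Consequently, it moves the line at relative distance $s\in[0,1]$
from the even side of a strip by $s$ periods in the direction of $\tau$.
\item In the direction of angle $\pi/n$, the surface $Y$ decomposes into closed cylinders, each
contained in one copy or in two consecutive copies. There is an affine multitwist $U$ in these
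cylinders. It commutes with $\tau$ and fixes their boundaries pointwise.
\end{enumerate}
In particular,
\begin{equation}
\label{eq:U}
U(W_i)\subset W_{i-1}\cup W_i\cup W_{i+1}\cup\mathcal S .
\end{equation}
So $U(W_0)$ meets only one $W_i$ with even index, and a high power of $T$ carries almost
everything else far away. This is the source of the exceptional measures.

Fix a continuous function $\ell:Y\to\R$ with $\ell\circ\tau=\ell+1$ which is bounded on $F$. If
an affine map $\phi$ commutes with $\tau$, then $\ell\circ\phi-\ell$ is bounded.

\begin{lemma}
\label{lem:peak}
There are $\rho>0$ and a non-zero measure $\nu$, which is a non-negative combination of the
area measures of the cylinders in $W_0$, such that
$$\int u\;d\big((T^aU)_*\nu\big)\longrightarrow\rho\int u\,d\nu\qquad(a\to+\infty)$$
for every continuous function $u$ with $|u|\leq Ce^{-\eta\ell}$ for some $C,\eta>0$.
\end{lemma}

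\begin{proof}
Let $P$ be a cylinder in $W_0$ and $\mu_P$ its area measure. We split the cylinder $U(P)$
according to \eqref{eq:U}.

For almost every point $y$ of $U(P)$ outside $W_0$, we have $\ell(T^ay)\to+\infty$ by 2.
Moreover $\ell(T^ay)$ is bounded below, uniformly in $y$ and $a\geq0$. By dominated
convergence this part contributes nothing in the limit.

On a cylinder $P'\subset W_0$, the map $T^a$ is an $a$-fold twist. By the Riemann--Lebesgue
lemma, the image of a bounded density converges weakly to its average over the horizontal
circles. The set $U(P)\cap P'$ is a union of parallelograms crossing $P'$, so this average is
constant. Hence $(T^aU)_*\mu_P$ converges, in the sense of the lemma, to
$$\sum_{P'\subset W_0}\frac{|U(P)\cap P'|}{|P'|}\;\mu_{P'} .$$
The coefficients form a non-negative matrix. Its diagonal is positive, because $U$ fixes the
points of a saddle connection passing through the interior of $P$. We take for $\rho$ its
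spectral radius and for $\nu$ a corresponding non-negative eigenvector.
\end{proof}

The map $\tau^{-1}T$ preserves the $W_i$ with odd index and moves everything else towards
$\ell=-\infty$. So the lemma also holds for $W_1$, $\tau^{-1}T$ and $-\ell$ in place of $W_0$,
$T$ and $\ell$. Note that $\tau^{-1}T$ has the same derivative as $T$.

\begin{proof}[Proof of Theorem 3]
We choose positive integers $a_1,a_2,\dots$ inductively. Put $\phi_0=\mathrm{id}$ and
$$\phi_k=\phi_{k-1}T^{a_k}U,\qquad \nu_k=\rho^{-k}(\phi_k)_*\nu .$$
Let $\theta_k$ be the image of the horizontal direction under $\phi_k$. The measure $\nu_k$ is a
combination of area measures of cylinders in direction $\theta_k$.

Let $a_k\to\infty$, with the earlier exponents fixed. Then $\theta_k\to\theta_{k-1}$ through
pairwise different directions. By Lemma~\ref{lem:peak}, $\nu_k\to\nu_{k-1}$, and the integrals
of $e^{-\eta\ell}$ converge as well for every $\eta>0$.

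Fix a complete metric for the vague topology on the Radon measures of $Y$, and an exhaustion of
$Y$ by compact sets $K_k$. Choose a continuous function $u\geq0$ with compact support in the
interior of $W_0$ and $\nu(u)>0$. Let $\mathcal O_0$ be the open set of measures $m$ with
\begin{equation}
\label{eq:peak}
m(u\circ\tau)+m(u\circ\tau^{-1})<m(u).
\end{equation}
For $k\geq1$, let $\mathcal O_k$ be the set of measures which give mass less than $1/k$ to every
closed straight segment of length at most $1$ in $K_k$. It is open, because these segments form
a compact family. We have $\nu_k\in\mathcal O_k$ for all $k\geq0$.

Start with a closed ball $B_0\subset\mathcal O_0$ around $\nu_0$ and a closed arc $J_0$ around
$\theta_0$. Enumerate the periodic directions. For sufficiently large $a_k$ we can choose a
closed ball $B_k$ around $\nu_k$ and a closed arc $J_k$ around $\theta_k$, both of diameter at
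most $2^{-k}$, such that:
\begin{itemize}
\item $B_k$ lies in $\mathcal O_k$ and in the interior of $B_{k-1}$;
\item $J_k$ lies in the interior of $J_{k-1}$ and misses the $k$th periodic direction;
\item $\int e^{-\eta\ell}\,d\nu_k\leq\int e^{-\eta\ell}\,d\nu_{k-1}+2^{-k}$ for
$\eta\in\{j,1/j : 1\leq j\leq k\}$.
\end{itemize}
We impose the corresponding conditions for $W_1$, $\tau^{-1}T$ and $-\ell$ at the same time. At
each step there are two choices with disjoint arcs. So we obtain uncountably many non-periodic
directions $\theta=\lim\theta_k$, each with a limit measure $m=\lim\nu_k$.

For a smooth function $\psi$ with compact support in $Y$ we have
$\int\partial_{\theta_k}\psi\,d\nu_k=0$. Hence $\int\partial_\theta\psi\,d\nu'=0$ for
$\nu'=m$. Moreover $m$ lies in every $\mathcal O_k$, so it has no mass on separatrices. Thus $m$
is an invariant measure in direction $\theta$.

A Maharam measure $m'$ satisfies $m'(u\circ\tau)+m'(u\circ\tau^{-1})\geq2m'(u)$. By
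\eqref{eq:peak}, the measure $m$ is not an integral of Maharam measures. So it has an ergodic
component which is not a Maharam measure.

By the third condition and lower semicontinuity, $\int e^{-\eta\ell}\,dm<\infty$ for every
$\eta>0$. Therefore
$$m_\eta(A)=\sum_{j\in\Z}e^{-\eta j}\,m(\tau^jA)$$
is finite on each translate of $F$, and it is a Maharam measure with parameter $\eta$. It
dominates $m$ and is not proportional to $m$, so it is not ergodic. The measure constructed from
$W_1$ gives the parameters $\eta<0$ in the same way.

Finally, both properties are preserved by the affine maps commuting with $\tau$. Their
derivatives form a lattice, whose orbits on the circle of directions are dense.
\end{proof}

By Theorem~1~b), the directions of Theorem~3 lie in a set of Hausdorff dimension less than $1$.
Their rays make deeper and deeper excursions into the cusp of the horizontal direction. So the
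condition on the cusps with strips cannot be removed from Theorem~2.

\end{document}
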